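# The hydrodynamic limit of dense soliton gases for the focusing and derivative nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the kinetic equation of soliton gas theory from the focusing NLS equation and from the derivative NLS equation. For $N$-soliton solutions with random phases, observed on space and time scales of order $N$, the local density of states converges almost surely to the unique weak solution of the kinetic equation. This holds for all times and at all densities, including condensates. We also prove that the kinetic equation has unique global solutions and that tagged solitons follow its characteristics. For NLS we obtain the limits of all local conserved densities and a central limit theorem for the mass.

## 1. Introduction

We consider
$$iu_T+u_{XX}+2|u|^2u=0\quad\text{(NLS)},\qquad iu_T+u_{XX}-iu^2\bar u_X+\tfrac12|u|^4u=0\quad\text{(DNLS)}.$$
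A soliton is labelled by $\lambda\in\mathbb C^+$. For DNLS, $\lambda$ is the square of the usual spectral parameter. Put
$$\eta=\operatorname{Im}\lambda,\qquad v=-4\operatorname{Re}\lambda,\qquad G(\lambda,\zeta)=\log\Big|\frac{\lambda-\bar\zeta}{\lambda-\zeta}\Big| .$$
The central prediction of soliton gas theory is due to Zakharov [23], El [6] and El–Kamchatnov [7]. It says that the density of states $f(d\lambda;x,t)$ obeys
$$\partial_tf+\partial_x(sf)=0,\qquad s(\lambda)=v(\lambda)+\frac1{\eta}\int G(\lambda,\zeta)\,[s(\lambda)-s(\zeta)]\,f(d\zeta).\tag{1}$$

**Previous results.**

- The velocity law has been verified for special deterministic condensates, which are asymptotically finite-gap. See [12] for mKdV and Wang–Wang [22], our starting point, for DNLS.
- For random NLS solitons, Girotti, Grava, McLaughlin and Najnudel [13] prove a law of large numbers and a central limit theorem on compact sets of $(X,T)$. They note that a rigorous derivation of (1) for random solitons is missing. Mazzuca and Piorkowski [19] treat a random Toda condensate on scales $\log N$.
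- For KdV, Doyon [4] defines soliton positions and relates them to conserved densities under a density condition. He leaves the kinetic equation open.
- Hydrodynamic limits are known for hard rods [2] and the box-ball system [3]. Aggarwal and Nicoletti [1] recently proved one for the Toda lattice at sufficiently small density, with data that are independent in the physical variables.
- Hübner and Doyon [15] solve equations of type (1) under a smallness condition which, as they note, excludes most soliton gases. Kuijlaars and Tovbis [16] solve the stationary dispersion relations.

**What is new.** We prove (1) for NLS and DNLS with general initial profiles and no smallness assumption. To my knowledge, this is the first such derivation for an integrable PDE. The gas is the random-phase $N$-soliton ensemble used in simulations [11]. It is specified through scattering data, with eigenvalues away from the real axis.

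The proof rests on two observations. First, random phases remove the cancellations in the tau function, so that a convex variational problem of Lax–Levermore type [17] applies to a focusing equation. Second, the logarithm of the tau function is convex, up to bounded errors, along iterated Bäcklund transformations. This determines the growth of the Jost solutions even inside the spectrum of the non-selfadjoint Lax operator. The coordinate $Z$ below comes from [5], and the use of potential theory to obtain positivity follows [16].

## 2. Results

Write $G\alpha=\int G(\cdot,\zeta)\,\alpha(d\zeta)$ and $\mathcal E(\alpha)=\int G\alpha\,d\alpha$. Fix a compact set $K\subset\mathbb C^+$ with $\mathbb C^+\setminus K$ connected. Every compact subset of $\mathbb C^+$ lies in such a set. Fix a probability measure $\mu$ on $K$ with $G\mu$ finite and continuous, for example a bounded density on a domain or on a smooth arc.

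### The kinetic equation

For a measure $\rho$ on $K\times\mathbb R$ put $\rho^I=\rho(\cdot\times I)$. Call $\rho$ *admissible* if it has compact support, its $K$-marginal is $\mu$, and
$$G\rho^I\le |I|\,\eta\quad\text{on }\mathbb C^+\text{ for every interval }I .$$
Evaluating at one point gives $\rho^I(K)\le C|I|$. So the condition says that $\rho=f(d\lambda;x)\,dx$ with $Gf\le\eta$. Equality on the support of $f$ defines a condensate [8].

A *solution* of (1) is a weakly continuous family of admissible measures $\rho_t=f(d\lambda;x,t)\,dx$, with locally uniformly bounded supports, together with a bounded Borel function $s$. The first equation must hold in distributions. The second must hold $f$-a.e., for a.e. $(x,t)$. We set
$$n(x,t)=\rho_t^{(-\infty,x]},\qquad Z(\lambda;x,t)=\eta\,(x-vt)-Gn(x,t)+\tfrac12G\mu .\tag{2}$$

**Theorem 1.** Every admissible $\rho_0$ is the initial value of exactly one solution $(\rho_t)_{t\in\mathbb R}$.

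The proof associates a solution $\rho[m]$ with each compactly supported measure $m(d\lambda,dy)$ on $K\times\mathbb R$ whose marginal is $\mu$. The solution with initial value $\rho_0$ is $\rho[m]$, where
$$m=\text{the image of }\rho_0\text{ under }(\lambda,x)\mapsto(\lambda,\,Z(\lambda;x,0)/\eta).\tag{3}$$

### Multisolitons

Let $(z,\kappa)=(1,0)$ for NLS and $(z,\kappa)=(\sqrt\lambda,1)$ for DNLS. The spectral problem is
$$\Phi_X=\Big[-i\lambda\sigma_3+z\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}+\frac{i\kappa}2|u|^2\sigma_3\Big]\Phi .\tag{4}$$
For $\zeta\in\mathbb C^+$ and $p\in\mathbb C^2\setminus\{0\}$, put $w=z(\zeta)$, $c=\zeta-\bar\zeta$, $d=d(p)=\bar w|p_1|^2+w|p_2|^2$, and
$$B(\lambda;\zeta,p)=I-\frac{c}{\lambda-\bar\zeta}\begin{pmatrix}\bar w|p_1|^2/d& z\,p_1\bar p_2/d\\ z\,p_2\bar p_1/\bar d&\bar w|p_2|^2/\bar d\end{pmatrix}.$$
Then $B(\zeta;\zeta,p)p=0$ and $\det B=b_\zeta(\lambda):=(\lambda-\zeta)/(\lambda-\bar\zeta)$. Since $\operatorname{Re}w>0$, we have $|d(p)|\asymp|p|^2$, locally uniformly in $\zeta$.

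Given distinct $\lambda_1,\dots,\lambda_N$ and nonzero vectors $q_j$, define
$$\chi_0=I,\qquad p_j=\chi_{j-1}(\lambda_j)q_j,\qquad \chi_j=B(\cdot\,;\lambda_j,p_j)\chi_{j-1},\qquad\chi=\chi_N,\qquad a=\det\chi .$$
We use the standard dressing theorem [18]. The matrix $\chi$ does not depend on the ordering. If $q_j=(1,\gamma_j)^{\mathsf T}$ with $\gamma_j=\gamma_j^0e^{2i\theta(\lambda_j)}$ and $\theta=\lambda X+2\lambda^2T$, then $u=2i\lim_{\lambda\to\infty}(\lambda/z)\chi_{12}$ is the $N$-soliton solution, and $\Psi=\chi e^{-i\theta\sigma_3}$ solves (4). Equivalently, $\chi\operatorname{diag}(1/a,1)$ solves the reflectionless Riemann–Hilbert problem, given for DNLS in [22, §2.1].

Let $u_N$ be this solution with $\gamma_j^0=\exp(2N\eta_jy_j+i\varphi_j)$. The parameters may depend on $N$. We assume:

**(H1)** The $\lambda_j\in K$ are distinct, the $y_j$ are uniformly bounded, $m_N=\frac1N\sum\delta_{(\lambda_j,y_j)}$ converges weakly to a measure $m$ with marginal $\mu$, and $N^{-2}\sum_{j\ne k}G(\lambda_j,\lambda_k)\to\mathcal E(\mu)$.

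**(H2)** The law of $(\varphi_1,\dots,\varphi_N)$ has density at most $e^{o(N^2)}$ with respect to the uniform law on the torus.

Independent samples from $m$ satisfy (H1) almost surely, by the strong law for U-statistics. (H2) allows independent uniform phases. It also allows arbitrary phases perturbed by independent uniform noise of width $e^{-o(N)}$.

**Theorem 2 (hydrodynamic limit).** For NLS or DNLS, assume (H1) and (H2), and let $\rho=\rho[m]$. Fix $t\in\mathbb R$ and $I=[x_1,x_2]$ with $x_1<x_2$, and take $T=Nt$. Each statement below holds almost surely.

(a) *Mass.* $\frac1N\int_{NI}|u_N|^2dX$ converges to $4\int\operatorname{Im}\lambda\,d\rho_t^I$ for NLS, and to $4\int\arg\lambda\,d\rho_t^I$ for DNLS.

(b) *Thouless formula.* The transfer matrix $\mathcal T$ of (4) across $NI$ satisfies
$$\tfrac1N\log\|\mathcal T\|\to\Lambda:=|I|\,\eta-G\rho^I_t\quad\text{in }L^1_{\rm loc}(\mathbb C^+).$$

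(c) *Density of states.* Consider (4) on $NI$ with boundary conditions $\Phi(Nx_1)\in\mathbb Cp$ and $\Phi(Nx_2)\in\mathbb Cp'$. For Lebesgue-a.e. $(p,p')$, the eigenvalue counting measure divided by $N$ converges vaguely in $\mathbb C^+$ to $\rho_t^I$.

(d) *Soliton content of the window.* The same limit holds for the discrete eigenvalues of the truncated field $u_N\mathbf 1_{NI}$ in either of two cases:

- (i) $K$ has zero area;
- (ii) the phases are independent and uniform, $x_1$ and $x_2$ lie in the spatial support of $\rho_t$, and $\Lambda>0$ a.e.

(e) *Trajectories.* Add one soliton with parameters $(\zeta,y)$ and any phase, where $\frac1N\sum_jG(\lambda_j,\zeta)\to G\mu(\zeta)$. Its eigenfunction $\Phi_N$ can be normalized so that, for each fixed $x$,
$$\tfrac1N\log|\Phi_N(Nx,Nt)|\to-|Z(\zeta;x,t)-y\operatorname{Im}\zeta|$$
if the right side is nonzero. Otherwise the lower limit is at least $0$.

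By Theorem 1, the limit at time $t$ is determined by the limit at time $0$ through (1). By (3), every admissible initial profile occurs. Every limit is admissible, so admissibility does not restrict the density.

Part (d) is the way the density of states is measured in experiments [21]. Part (e) applies to any tagged soliton of an independent sample. It localizes the soliton on a level set of $Z$. By (8) below, these level sets are the characteristics $\dot x=s$.

For NLS, let $\varrho_k$ be the $k$-th local conserved density, normalized so that one soliton carries the charge $2\operatorname{Im}\lambda^k$. Thus $\varrho_1,\varrho_2,\varrho_3$ are multiples of the mass, momentum and energy densities, up to total derivatives.

**Theorem 3.** Consider NLS with independent uniform phases.

(a) Under (H1), for every $k\ge1$,
$$\frac1N\int_{NI}\varrho_k(X,Nt)\,dX\to2\int\operatorname{Im}\lambda^k\,d\rho^I_t\quad\text{in }L^1(\mathbb P).$$

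(b) Let the $(\lambda_j,y_j)$ be independent with law $m$, and independent of the phases. Suppose that $\mu$ gives every disc of radius $r$ mass at most $Cr^\alpha$, for some $\alpha\in(0,1]$. For $\psi\in C_c^2(\mathbb R)$ put $\Xi(\lambda,y)=2\int\psi''(x)\,|Z(\lambda;x,t)-\eta y|\,dx$. Then
$$\mathbb E\,\Big|\int\psi(x)|u_N(Nx,Nt)|^2dx-4\int\psi\eta\,d\rho_t-\int\Xi\,d(m_N-m)\Big|\le \frac{C\log N}N .$$
In particular, the mass fluctuations multiplied by $\sqrt N$ are asymptotically jointly Gaussian, for any finite set of pairs $(\psi,t)$, with covariances $\operatorname{Cov}_m(\Xi,\Xi')$.

Some randomness of the phases is necessary. Section 9 gives a counterexample without it.

## 3. The variational problem

We use standard potential theory [10; 20, §II.5]. Let $\mathcal H$ be the completion of $C_c^\infty(\mathbb C^+)$ for $\langle g,g'\rangle=\frac1{2\pi}\int\nabla g\cdot\nabla g'$.

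- Multiplication by a test function is bounded on $\mathcal H$.
- If $\alpha$ is a signed measure on $K$ with $G|\alpha|$ bounded, then $G\alpha\in\mathcal H$ is quasi-continuous. Moreover $\langle G\alpha,g\rangle=\int g\,d\alpha$ for quasi-continuous $g\in\mathcal H$. In particular $\mathcal E(\alpha)>0$ unless $\alpha=0$.
- (Domination principle.) If also $\alpha\ge0$, and $G\alpha\le W$ holds $\alpha$-a.e. for a nonnegative superharmonic $W$, then $G\alpha\le W$ everywhere.

The continuous kernels
$$G_r(\lambda,\zeta)=\frac12\log\frac{|\lambda-\bar\zeta|^2+r^2}{|\lambda-\zeta|^2+r^2}=\frac12\int_0^\infty e^{-\xi r^2}\big(e^{-\xi|\lambda-\zeta|^2}-e^{-\xi|\lambda-\bar\zeta|^2}\big)\frac{d\xi}\xi$$
increase to $G$ as $r\downarrow0$. They are positive semidefinite, being mixtures of Dirichlet heat kernels. By Dini's theorem $G_r\mu\to G\mu$ locally uniformly. Hence $G\nu$ is continuous whenever $|\nu|\le\mu$.

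For $\sigma:K\times\mathbb R\to[-1,1]$, let $\nu_\sigma$ be the $K$-marginal of $\sigma m$. For $h\in L^1(m)$ define
$$F[h]=\max_\sigma\Big\{\int\sigma h\,dm-\tfrac12\mathcal E(\nu_\sigma)\Big\}.$$

**Lemma 4.** The maximum is attained, and all maximizers have the same $\nu=\nu_\sigma$. A function $\sigma$ is a maximizer if and only if $\sigma=\operatorname{sgn}(h-G\nu_\sigma)$ holds $m$-a.e. on $\{h\ne G\nu_\sigma\}$. For $g\in L^1(\mu)$,
$$\tfrac{d}{d\varepsilon}F[h+\varepsilon g]\big|_{\varepsilon=0}=\int g\,d\nu .$$

*Proof.* Since $G\in L^1(\mu\otimes\mu)$, the functional is weak-$*$ continuous on the unit ball of $L^\infty(m)$. It is concave, and $\mathcal E$ is strictly convex. This gives existence, uniqueness of $\nu$, and the first-order characterization.

If $\sigma_\varepsilon$ is a maximizer for $h+\varepsilon g$, then
$$\varepsilon\int g\,d\nu\le F[h+\varepsilon g]-F[h]\le\varepsilon\int g\,d\nu_{\sigma_\varepsilon}.$$
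Every weak-$*$ limit point of $\sigma_\varepsilon$ is a maximizer for $h$. So $\int g\,d\nu_{\sigma_\varepsilon}\to\int g\,d\nu$. ∎

The discrete counterpart of $F$ is an Ising ground state energy. With $G_{jk}=G(\lambda_j,\lambda_k)$, put
$$E(\gamma)=\max_{\sigma\in\{\pm1\}^N}\Big\{-\sum_j\sigma_j\log|\gamma_j|-\sum_{j<k}G_{jk}\sigma_j\sigma_k\Big\}.\tag{5}$$
Call a sequence $\zeta_N\to\zeta\in\mathbb C^+$ *regular* if $\frac1N\sum_jG(\lambda_j,\zeta_N)\to G\mu(\zeta)$.

**Lemma 5.** Assume (H1). Let $h$ be continuous, let $\zeta_N$ be regular, and let $\varepsilon_N\to\varepsilon$. If $-\frac1N\log|\gamma_j|=h(\lambda_j,y_j)+\varepsilon_NG(\lambda_j,\zeta_N)$, then $N^{-2}E(\gamma)\to F[h+\varepsilon G(\cdot,\zeta)]$.

*Proof.* Replace $G$ by $G_r$ everywhere. Since $G-G_r\ge0$, (H1) and regularity show that the error, uniformly in $\sigma$, vanishes as $N\to\infty$ and then $r\to0$. So we may assume that the kernel is continuous.

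For any choice of signs, the measures $\frac1N\sum\sigma_j\delta_{(\lambda_j,y_j)}$ have limit points $\sigma m$ with $|\sigma|\le1$. This gives the upper bound.

For the lower bound it suffices, by density, to treat continuous $\sigma$. Choose independent signs with means $\sigma(\lambda_j,y_j)$ and take expectations. ∎

## 4. Proof of Theorem 1

Given $m$, apply Lemma 4 to $h_{x,t}=2\eta(x-vt-y)$. Put $n(x,t)=(\nu+\mu)/2$ and define $Z$ by the second formula in (2). Then $0\le n\le\mu$ and $h_{x,t}-G\nu=2(Z-\eta y)$. The optimality condition reads
$$\sigma=\operatorname{sgn}(Z-\eta y)\quad m\text{-a.e. on }\{Z\ne\eta y\}.\tag{6}$$
Disintegrate $m=\mu(d\lambda)\,m_\lambda(dy)$. By (6), $dn/d\mu$ lies between $m_\lambda(\eta y<Z)$ and $m_\lambda(\eta y\le Z)$. Hence, for any two points $(x,t)$ and $(x',t')$,
$$(Z'-Z)\,(n'-n)\ge0\quad\text{as a measure on }K.\tag{7}$$

**Step 1: monotonicity.** Fix $R>\max_K|\lambda|$. Suppose that $\Delta x=x'-x$ and $\Delta t=t'-t$ satisfy $\Delta x\ge8R|\Delta t|$. We claim that $\delta=n'-n\ge0$.

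Write $W=Z'-Z=L-G\delta$, where $L=\operatorname{Im}(\lambda\Delta x+2\lambda^2\Delta t)$. The function $L$ is nonnegative on the half-disc $V=\{|\lambda|<R\}\cap\mathbb C^+$. Its radial derivative at $Re^{i\vartheta}$ is
$$\sin\vartheta\,(\Delta x+8R\Delta t\cos\vartheta)\ge0 .$$
So extending $L$ outside $V$ by $L(R^2/\bar\lambda)$ gives a nonnegative superharmonic function $\tilde L$.

By (7), $G\delta^+\le G\delta^-+\tilde L$ holds $\delta^+$-a.e. By the domination principle it holds everywhere. Thus $W\ge0$ on $V$. Then (7) shows that $\delta^-$ is carried by $\{W=0\}$.

Take $0\le\psi\in C_c^\infty(V)$ and pair $\delta$ with $\psi\,(1-W/\varepsilon)^+$. Since $L$ is harmonic,
$$2\pi\int\psi\,(1-W/\varepsilon)^+d\delta=\frac1\varepsilon\int_{\{W<\varepsilon\}}\psi|\nabla W|^2-\int(1-W/\varepsilon)^+\,\nabla W\cdot\nabla\psi .$$
The last integral tends to $0$ as $\varepsilon\to0$, because $\nabla W=0$ a.e. on $\{W=0\}$. So $\delta\ge0$ on $\{W=0\}$, and therefore $\delta^-=0$.

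If $\Delta t=0$, we can use $L=\eta\,\Delta x$ itself in place of $\tilde L$. This gives $G\delta\le\eta\,\Delta x$ on all of $\mathbb C^+$.

**Step 2: the continuity equation.** By (6), $n=0$ for $x<-C(1+|t|)$ and $n=\mu$ for $x>C(1+|t|)$. By Step 1, $n(\cdot,t)$ is the distribution function of an admissible measure $\rho_t$. This defines $\rho[m]$.

Step 1 also gives $n(x-8R|\varepsilon|,t)\le n(x,t+\varepsilon)\le n(x+8R|\varepsilon|,t)$. So $\rho_t$ is weakly continuous and $|\partial_tn|\le8R\,\partial_xn$ as measures. Hence $\partial_tn=-sf$ with $|s|\le8R$. This is the first equation in (1).

**Step 3: regularity.** Consider any family that satisfies the definition of a solution, except possibly the second equation in (1). The function $A=Gn$ has distributional derivatives $A_x=Gf$ and $A_t=-G(sf)$. Since $Gf\le\eta$, $f(K)\le C$ and $s$ is bounded, these derivatives are bounded in $\mathcal H$ and in the supremum norm.

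So $(x,t)\mapsto A$ is Lipschitz in both norms. It is a.e. differentiable as a map into the Hilbert space $\mathcal H$. We have $Z_x=\eta-Gf$ and $Z_t=-\eta v+G(sf)$. The second equation in (1) is therefore equivalent to
$$Z_t+sZ_x=0\qquad f\text{-a.e.}\tag{8}$$

**Step 4: $\rho[m]$ satisfies (8).** For $0\le\psi\in C_c^\infty(\mathbb C^+)$, (7) says that $\langle A'-A,\psi(Z'-Z)\rangle\ge0$. At a point of differentiability, let $(x',t')$ approach $(x,t)$ in the direction $(\beta,1)$. We get
$$\int\psi\,(\beta Z_x+Z_t)(\beta-s)\,df\ge0 .$$
Thus, $f$-a.e., $(\beta Z_x+Z_t)(\beta-s)\ge0$ for all rational $\beta$. Letting $\beta\to s$ from both sides gives (8).

**Step 5: every solution has this form.** Take any solution. Let $m_t$ be the image of $\rho_t$ under $(\lambda,x)\mapsto(\lambda,Z(\lambda;x,t)/\eta)$. For $\psi\in C_c^\infty(\mathbb C^+)$ and $k\ge1$, put $Y=\psi Z^k$.

By Step 3, $Y$ is locally Lipschitz into $\mathcal H$. Its derivatives have the quasi-continuous representatives $k\psi Z^{k-1}Z_x$ and $k\psi Z^{k-1}Z_t$. In distributions,
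$$\partial_t\langle A_x,Y\rangle-\partial_x\langle A_t,Y\rangle=\langle A_x,Y_t\rangle-\langle A_t,Y_x\rangle=\int k\psi Z^{k-1}(Z_t+sZ_x)\,df=0 .$$
The first equality follows by mollifying $A$ in $(x,t)$. Integrating in $x$ shows that $\int\psi Z^k\,d\rho_t$ is constant in $t$. Hence $m_t=m_0$.

Fix $(x,t)$. Define $\sigma$ by requiring that $\frac{1+\sigma}2m_t$ be the image of the restriction of $\rho_t$ to $K\times(-\infty,x]$. By admissibility, $Z$ is nondecreasing in $x$, so $\sigma$ satisfies (6). By Lemma 4, $\rho_t=\rho[m_0]_t$. This proves uniqueness.

The last paragraph used only admissibility at the given time. Applied to an admissible $\rho_0$, it shows that the measure (3) satisfies $\rho[m]_0=\rho_0$. This proves existence. ∎

## 5. The tau function

For vectors $q,q'$ attached to points $\lambda,\lambda'$, put
$$k(q,q')=\frac{\bar z'q_1\bar q_1'+z\,q_2\bar q_2'}{\lambda-\bar\lambda'} .$$
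If $p$ is attached to $\zeta$, then $k(p,p)=d/c$. With $B=B(\cdot\,;\zeta,p)$, we claim that
$$k\big(B(\lambda)q,B(\lambda')q'\big)=k(q,q')-\frac{k(q,p)\,k(p,q')}{k(p,p)} .\tag{9}$$

To check this, put
$$\alpha=\frac{\bar wq_1\bar p_1+zq_2\bar p_2}{\lambda-\bar\zeta},\qquad\beta=\frac{zq_1\bar p_1+\bar wq_2\bar p_2}{\lambda-\bar\zeta},$$
and define $\alpha',\beta'$ likewise. Then $Bq=q-c\,(\alpha p_1/d,\ \beta p_2/\bar d)^{\mathsf T}$, $k(q,p)=\alpha$ and $k(p,q')=-\bar\beta'$. We expand $(\lambda-\bar\lambda')[k(Bq,Bq')-k(q,q')]$.

- For NLS, $\alpha=\beta$, and the result is $(c\alpha\bar\alpha'/d)[(\lambda-\bar\zeta)-(\bar\lambda'-\zeta)-c]$.
- For DNLS, substitute $q_1\bar p_1=z\beta-\bar w\alpha$ and $q_2\bar p_2=z\alpha-\bar w\beta$, and similarly for $q'$. The terms in $\alpha\bar\alpha'$ and $\beta\bar\beta'$ vanish, because $w\bar d-\bar wd=c|p_1|^2$ and $wd-\bar w\bar d=c|p_2|^2$. The two terms in $\beta\bar\alpha'$ cancel.

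In both cases what remains is $c(\lambda-\bar\lambda')\alpha\bar\beta'/d$. This proves (9).

By (9) and repeated Schur complements,
$$D(q_1,\dots,q_N):=\det\big(k(q_j,q_l)\big)=\prod_jk(p_j,p_j)\ne0 .\tag{10}$$
For $q_j=(1,\gamma_j)^{\mathsf T}$ define
$$\tau(\gamma)=|D|\,\prod_j\frac{2\eta_j}{|z(\lambda_j)\gamma_j|}\;\exp\sum_{j<k}G_{jk}.$$
For NLS we have the classical formula $|u|^2=\partial_X^2\log\tau$ [18].

**Lemma 6.** There is $C=C(K)$ such that $\log\tau\le E(\gamma)+CN$ for all $\gamma$. If the moduli $|\gamma_j|$ are fixed and the phases are independent and uniform, then
$$\mathbb E\,\tau^{-1/4}\le e^{CN-E(\gamma)/4}.$$

*Proof.* Put soliton $j$ last in (10). Let $D'$ and $\chi'$ belong to the other solitons, whose vectors may be arbitrary. Then
$$|D|\asymp|D'|\,|\chi'(\lambda_j)q_j|^2,\qquad q_j=e_1+\gamma_je_2 .$$
For any vectors $g,g'$ we have
$$|g+g'|\le2\max(|g|,|g'|),\qquad \int_0^{2\pi}|g+e^{i\varphi}g'|^{-1/2}d\varphi\le C\max(|g|,|g'|)^{-1/2}.$$
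The second bound follows by projecting on the longer vector.

So $|D|$ is at most $C$ times the larger of the two values obtained by replacing $q_j$ by $e_1$ or by $\gamma_je_2$. Also, the $\varphi_j$-average of $|D|^{-1/4}$ is at most $C$ times its value after either replacement.

Do this for every $j$, writing $\sigma_j=1$ for the choice $e_1$ and $\sigma_j=-1$ for the choice $\gamma_je_2$. The resulting matrix consists of two Cauchy blocks. Cauchy's formula gives
$$\big|\det\big((\lambda_j-\bar\lambda_k)^{-1}\big)\big|=\prod_j(2\eta_j)^{-1}\prod_{j<k}e^{-2G_{jk}} .$$
So the resulting determinant, normalized as in $\tau$, is exactly the exponential of the bracket in (5). Both claims follow. ∎

By Jensen's inequality, independent uniform phases give
$$\mathbb E\,|\log\tau-E(\gamma)|\le CN .\tag{11}$$
Under (H2), Markov's inequality gives, for each $\delta>0$,
$$\mathbb P\big(|\log\tau-E(\gamma)|>\delta N^2\big)\le e^{-\delta N^2/4+o(N^2)} .\tag{12}$$
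Both bounds are unaffected by multiplying the $\gamma_j$ by deterministic nonzero numbers.

**Lemma 7.** Let $\zeta\in\mathbb C^+\setminus\{\lambda_j\}$. For $l\in\mathbb Z$ put $\ell(l)=\log\tau\big((\gamma_j\,b_\zeta(\lambda_j)^{-l})_j\big)$. Then
$$\ell(1)-\ell(0)=\log\frac{|\chi(\zeta)e_1|^2}{|a(\zeta)|}+O(1),\qquad\ell(-1)-\ell(0)=\log\frac{|\chi(\zeta)e_2|^2}{|a(\zeta)|}+O(1),$$
and
$$\ell(l+1)+\ell(l-1)-2\ell(l)\ge-C .$$
The constants do not depend on $N$, $\gamma$ or $l$, and they are locally uniform in $\zeta$.

*Proof.* Add the soliton $(\zeta,e_1)$ and compute (10) in two orders. Placed last, it multiplies $D$ by $d(\chi(\zeta)e_1)/c$. Placed first, it contributes $d(e_1)/c$ and replaces each $q_j$ by $\operatorname{diag}(b_\zeta(\lambda_j),1)q_j$. Since $\prod_j|b_\zeta(\lambda_j)|=|a(\zeta)|$, the first formula follows. The second follows in the same way from $(\zeta,e_2)$.

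Add the two formulas and use $|\chi e_1|\,|\chi e_2|\ge|\det\chi|=|a|$. This gives the inequality for $l=0$. Since $\gamma$ is arbitrary, it holds for all $l$. ∎

## 6. Growth of the Jost solutions

Assume (H1) and (H2). Fix $(x,t)$, evaluate $\chi$ at $(Nx,Nt)$, and write $n=n(x,t)$ and $\nu=2n-\mu$.

**Proposition 8.** Let $\zeta_N\to\zeta\in\mathbb C^+$ be deterministic. Almost surely, along every subsequence on which $\zeta_N$ is regular,
$$\tfrac1N\log|\chi(\zeta_N)e_1|\to-Gn(\zeta),\qquad\tfrac1N\log|\chi(\zeta_N)e_2|\to-G(\mu-n)(\zeta).$$
Almost surely, these limits also hold locally in measure as functions of $\zeta$, with $\zeta_N=\zeta$.

*Proof.* Use Lemma 7 at $\zeta_N$. We have $-\log|\gamma_j|=Nh_{x,t}(\lambda_j,y_j)$ and $\log|b_\zeta|=-G(\cdot,\zeta)$. By (12), Borel–Cantelli and Lemma 5, for all rational $\varepsilon$,
$$N^{-2}\ell(\lfloor\varepsilon N\rfloor)\to\mathcal F(\varepsilon):=F[h_{x,t}-\varepsilon G(\cdot,\zeta)].$$
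The sequence $\ell(l)+Cl^2$ is convex. So, for rational $\varepsilon>0$, all limit points of $(\ell(1)-\ell(0))/N$ and of $(\ell(0)-\ell(-1))/N$ lie between
$$\frac{\mathcal F(0)-\mathcal F(-\varepsilon)}\varepsilon-C\varepsilon\qquad\text{and}\qquad\frac{\mathcal F(\varepsilon)-\mathcal F(0)}\varepsilon+C\varepsilon .$$
By Lemma 4, both bounds tend to $-G\nu(\zeta)$ as $\varepsilon\to0$. Regularity gives $\frac1N\log|a(\zeta_N)|\to-G\mu(\zeta)$. The limits now follow from Lemma 7.

By Fubini, almost surely the conclusion holds for a.e. constant sequence $\zeta$. Also $\frac1N\sum_jG(\lambda_j,\cdot)\to G\mu$ in $L^1_{\rm loc}$. So every subsequence has a further subsequence along which a.e. $\zeta$ is regular. This gives convergence in measure. ∎

In terms of $\Psi$, the proposition says
$$\tfrac1N\log|\Psi e_1|\to Z-\tfrac12G\mu,\qquad\tfrac1N\log|\Psi e_2|\to-Z-\tfrac12G\mu,\qquad\tfrac1N\log|\det\Psi|\to-G\mu .\tag{13}$$

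We also need the diagonal entries. Write $P^*(\lambda)=\overline{P(\bar\lambda)}$. By induction on $N$,
$$\prod_j(\lambda-\bar\lambda_j)\,\chi=\begin{pmatrix}P&zQ\\-zQ^*&P^*\end{pmatrix},\tag{14}$$
where $P,Q$ are polynomials in $\lambda$, $P$ is monic of degree $N$, and $\deg Q<N$. Each factor $(\lambda-\bar\lambda_j)B$ is uniformly bounded on compact sets, so $|P|\le C^N$ there.

We use the following compactness theorem [14, Theorem 4.1.9]. A sequence of subharmonic functions on a domain that is locally uniformly bounded above either tends locally uniformly to $-\infty$, or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function.

**Lemma 9.** Let $\omega$ be the sum of $n$ and the reflection of $\mu-n$ in $\mathbb R$. Let $U=\int\log|\cdot-\zeta|\,\omega(d\zeta)$, and let $\Omega$ be the complement in $\mathbb C$ of $K$ and its reflection. Almost surely $\frac1N\log|P|\to U$ in $L^1_{\rm loc}(\Omega)$.

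*Proof.* Since $P$ is monic, the mean of $\frac1N\log|P|$ over $|\lambda|=R$ is at least $\log R$. So the sequence is precompact in $L^1_{\rm loc}(\mathbb C)$.

Let $\tilde U$ be a subharmonic limit point. Proposition 8 bounds both $P$ and $P^*$ on $\mathbb C^+$, and gives $\tilde U\le U$ a.e. in $\mathbb C$. For large $R$ the circular mean of $U$ equals $\log R$. Hence $\tilde U=U$ near infinity. On the connected set $\Omega$, the function $\tilde U-U$ is subharmonic and nonpositive. It vanishes by the maximum principle. ∎

## 7. Proof of Theorem 2

**(a), NLS.** The functions $x\mapsto N^{-2}\log\tau(Nx,Nt)$ are convex. By (12) and Lemma 5, they converge almost surely to $F[h_{x,t}]$ at all rational $x$. By convexity and Lemma 4, their derivatives converge at every $x$ to $2\int\eta\,d(2n-\mu)$. Now use $|u|^2=\partial_X^2\log\tau$.

**(a), DNLS.** As $X\to-\infty$, $\chi\to\operatorname{diag}(1,a)$. So (4) at $\lambda=0$ gives
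$$\chi_{11}(0)=\exp\Big(\frac i2\int_{-\infty}^X|u|^2\Big).$$
Taking determinants in (14) gives $|P|^2=\prod|\lambda-\lambda_j|^2+|\lambda||Q|^2>0$ for $\lambda\le0$. Thus the zeros $\xi_i$ of $P$ avoid $(-\infty,0]$, and the sum of their principal arguments is continuous in $X$. Therefore
$$\frac12\int_{-\infty}^X|u|^2=\sum_i\arg\xi_i+\sum_j\arg\lambda_j .$$

Choose $\psi\in C_c^\infty(\mathbb C\setminus\mathbb R)$ with $0\le\psi\le1$ and $\psi=1$ near $\mathbb C\setminus\Omega$. The Laplacians of $\psi$ and of $\psi\arg$ have compact support in $\Omega$. So Lemma 9 gives
$$\tfrac1N\sum\psi(\xi_i)\to1,\qquad\tfrac1N\sum\psi(\xi_i)\arg\xi_i\to\int\arg\,d\omega .$$
Since $\arg$ is bounded, $\frac1N\sum\arg\xi_i\to\int\arg\,d\omega=\int\arg\,d(2n-\mu)$. This proves (a).

For both equations, these formulas also show that the total mass is at most $CN$.

**(b).** We have $\mathcal T=\Psi(Nx_2)\Psi(Nx_1)^{-1}$ and $\Lambda=Z(\cdot\,;x_2,t)-Z(\cdot\,;x_1,t)\ge0$. By (13) and Cramer's rule,
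$$\|\mathcal T\|\le e^{o(N)}(e^{N\Lambda}+e^{-N\Lambda}).$$
The matching lower bound is $\|\mathcal T\|\ge|\Psi(Nx_2)e_1|/|\Psi(Nx_1)e_1|$. So $\frac1N\log\|\mathcal T\|\to\Lambda$ locally in measure.

These functions are subharmonic. By (4), Grönwall's inequality and the mass bound, they are locally uniformly bounded above. The compactness theorem gives convergence in $L^1_{\rm loc}$.

**(c).** The eigenvalues are the zeros of $\det(\mathcal Tp,p')$, counted with multiplicity. For any fixed matrix $\mathcal T$, the unit vectors $(p,p')$ with $|\det(\mathcal Tp,p')|<N^{-2}\|\mathcal T\|$ have normalized measure at most $2N^{-2}$.

Apply Borel–Cantelli and Fubini. For a.e. $(p,p')$, almost surely, $\frac1N\log|\det(\mathcal Tp,p')|\to\Lambda$ in measure, and hence in $L^1_{\rm loc}$. Taking Laplacians gives the claim, because $\frac1{2\pi}\Delta\Lambda=\rho^I_t$.

**(d).** The eigenvalues of the truncated field are the zeros of
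$$\mathcal T_{11}=\big[\Psi_{11}(Nx_2)\Psi_{22}(Nx_1)-\Psi_{12}(Nx_2)\Psi_{21}(Nx_1)\big]/a .$$
By (13), the second term has exponential rate at most $-\Lambda$. It suffices to show that $\Lambda>0$ a.e., and that $\chi_{11}$ and $\chi_{22}$ have the same rates as their columns at the endpoints. Then $\frac1N\log|\mathcal T_{11}|\to\Lambda$, and we conclude as in (c).

In case (i) the rates are given by Lemma 9. Also $\Lambda$ is nonnegative, harmonic and not identically zero on $\mathbb C^+\setminus K$, so it is positive there.

In case (ii), let $x$ be an endpoint. There is $(\lambda_*,y_*)\in\operatorname{supp}m$ with $Z(\lambda_*;x,t)=\eta_*y_*$. Otherwise (6) would make $n(\cdot,t)$ constant near $x$. Approximating by $G_r$ in (H1) gives
$$\frac1N\sum_j\Big|\frac1N\sum_{k\ne j}G_{jk}-G\mu(\lambda_j)\Big|\to0 .$$
So we can choose $j=j(N)$ with $(\lambda_j,y_j)\to(\lambda_*,y_*)$ and with $\lambda_j$ regular for the other solitons.

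Put soliton $j$ last, so that $\chi=B(\cdot\,;\lambda_j,p)\chi'$. Here $p=W(1,e^{i\varphi})^{\mathsf T}$, where $W=\chi'(\lambda_j)\operatorname{diag}(1,|\gamma_j|)$ and $\varphi$ is uniform and independent of $\chi'$. Deleting one soliton does not affect Proposition 8. It shows that the two columns of $W$ have the same rate, and that $\det W$ has twice that rate. So the condition number of $W$ is $e^{o(N)}$ almost surely.

Fix $\zeta$. Put $q=\chi'(\zeta)e_1$, $b=b_{\lambda_j}(\zeta)$ and $w=z(\lambda_j)$. Then
$$d(p)\,\chi_{11}(\zeta)=q_1\big(b\bar w|p_1|^2+w|p_2|^2\big)-(1-b)\,z(\zeta)\,q_2\,p_1\bar p_2=:p^*Sp .$$
For a.e. $\zeta$, the limit of $b\bar w/w$ is not real. The matrix $S$ is triangular. By compactness, it then stays at distance at least $c_\zeta|q|$ from the complex multiples of Hermitian matrices, with $c_\zeta>0$.

Now $p^*Sp$ is a trigonometric polynomial of degree one in $\varphi$. Its three coefficients control the distance from $W^*SW$ to $\mathbb C\sigma_3$. Hence one of them is at least $e^{-o(N)}\|W\|^2|q|$. Such a polynomial is smaller than $e^{-\delta N}$ times its largest coefficient with probability at most $Ce^{-\delta N/2}$.

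By Borel–Cantelli, $|\chi_{11}(\zeta)|\ge e^{-o(N)}|\chi(\zeta)e_1|$ almost surely. The argument for $\chi_{22}$ is symmetric. Fubini completes the proof of (d).

**(e).** Put the new soliton last, with $p=\Psi(\zeta)(e^{-N\eta y},e^{N\eta y+i\varphi})^{\mathsf T}$ and $\eta=\operatorname{Im}\zeta$. Its eigenfunction is $B(\zeta;\zeta,p)\Psi(\zeta)e_1$. Directly from the definition of $B$,
$$|B(\zeta;\zeta,p)q|=\frac{|w|\,|p|\,|\det(q,p)|}{|d(p)|}\asymp\frac{|\det(q,p)|}{|p|} .$$
The Wronskian $\det(\Psi e_1,p)$ is a nonzero constant. So we can normalize $|\Phi_N|\asymp e^{-NG\mu(\zeta)/2}/|p|$. By (13), the two summands of $p$ have rates $\pm(Z-\eta y)-\frac12G\mu$. The claim follows. ∎

## 8. Proof of Theorem 3

In this section the equation is NLS and the phases are independent and uniform. An $N$-soliton can have amplitude of order $N$. We first show that random phases make it much smaller.

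**Lemma 10.** Let $\Pi$ be a polynomial in $u$, $\bar u$ and their $X$-derivatives, evaluated at one point. Then $\mathbb E|\Pi|\le C(\log N)^C$ for $N\ge2$ and all moduli $|\gamma_j|$, with $C=C(K,\Pi)$.

*Proof.* Expand $\Gamma=\chi_{21}/\chi_{11}=\sum_{k\ge1}\Gamma_k\lambda^{-k}$. By (4), $\Gamma_X=2i\lambda\Gamma-\bar u-u\Gamma^2$. So $\Pi$ is a fixed polynomial in finitely many $\Gamma_k$ and $\bar\Gamma_k$. In a product of $M$ factors $B$ with bounded poles, the coefficient of $\lambda^{-k}$ is $O(M^k)$. In particular $\Gamma_k=O(N^k)$.

Let $R=2\max_K|\lambda|$ and
$$g(\lambda)=\frac{\lambda^M-iR^M}{\lambda^M+iR^M}.$$
Then $g=-1+O(2^{-M})$ on $K$. Also $g=b_+/b_-$, where $b_\pm$ are products of factors $b_\zeta$ with $|\zeta|=R$, and there are $M$ factors in total.

Add solitons with vector $e_1$ at the zeros of $b_+$ and with vector $e_2$ at the zeros of $b_-$. Placing them first or last gives
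$$\tilde\chi\,\operatorname{diag}(b_+,b_-)=\mathcal B\,\chi .$$
Here $\tilde\chi$ has parameters $\gamma_j/g(\lambda_j)$, and $\mathcal B$ is a product of $M$ factors. Hence
$$\tilde\Gamma-\Gamma=\mathcal B_{21}+(\mathcal B_{22}-1)\Gamma-(\mathcal B_{11}-1)\tilde\Gamma-\mathcal B_{12}\Gamma\tilde\Gamma .$$
Put $\epsilon_k=\tilde\Gamma_k+\Gamma_k$. The $k$-th coefficient on the left is $\epsilon_k-2\Gamma_k$. On the right, only $\Gamma_l$ and $\tilde\Gamma_l$ with $l<k$ occur. By induction,
$$|\Pi|\le C\Big(M+\sum_{k\le C}|\epsilon_k|\Big)^C,\tag{15}$$
with $C$ independent of $M$ and $N$.

Replacing $\gamma$ by $-\gamma$ changes the sign of $\Gamma$. So $\epsilon_k$ is the change in $\Gamma_k$ when each $-\gamma_j$ is multiplied by a fixed number $1+O(2^{-M})$. Make these changes one at a time, putting soliton $j$ last.

The last factor depends smoothly on $[p_j]\in\mathbb{CP}^1$, which is a Möbius image of $\gamma_j$. By conformality, the speed of $[p_j]$ is the same in every direction of $\log\gamma_j$. The integral of this speed over the phase is the length of a circle on the sphere, so it is bounded. Hence $[p_j]$ moves by $O(2^{-M})$ in expectation.

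Summing over $j$ gives $\mathbb E|\epsilon_k|\le CN^k2^{-M}$. Since also $|\epsilon_k|\le CN^k$, the lemma follows from (15) with $M$ a large multiple of $\log N$. ∎

**Proof of (a).** Multiplying $\gamma_j$ by $e^{it_k\lambda_j^k}$ generates the $k$-th flow of the NLS hierarchy. We use its standard tau structure [9]: the second derivatives $\partial_{t_k}\partial_{t_l}\log\tau$ are universal differential polynomials in $u,\bar u$, and $\varrho_k=\partial_X\partial_{t_k}\log\tau$. By Lemma 10, adding a total derivative to $\varrho_k$ does not affect the claim.

At $(Nx,Nt)$, regard $L=\log\tau$ and $E$ as functions of $t_k$. Lemma 10 gives $\mathbb E|L''|\le C(\log N)^C$ for every $t_k$. By Taylor's formula and (11),
$$\mathbb E\Big|L'(0)-\frac{E(\sqrt N)-E(0)}{\sqrt N}\Big|\le C\sqrt N(\log N)^C .$$
The function $E$ is convex, and $N^{-2}E(\varepsilon N)\to F[h_{x,t}+\varepsilon\operatorname{Im}\lambda^k]$ by Lemma 5. By convexity and Lemma 4, the difference quotient divided by $N$ tends to $\int\operatorname{Im}\lambda^k\,d(2n-\mu)$. Subtracting the values at $x_2$ and $x_1$ proves (a). ∎

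**Proof of (b).** Fix $(x,t)$ and write $h=h_{x,t}$. Take $r=N^{-1/\alpha}$. Since $G-G_r\le\frac12\log(1+r^2/|\lambda-\zeta|^2)$, we have $(G-G_r)\mu\le C/N$. Also $G_r\le C\log N$ on $K\times K$. So
$$R_N=N^{-2}\Big[\sum_{j<k}(G-G_r)(\lambda_j,\lambda_k)+\frac12\sum_jG_r(\lambda_j,\lambda_j)\Big]$$
is nonnegative and has mean $O(\log N/N)$.

For signs $\sigma_j$, put $\hat\sigma=\frac1N\sum\sigma_j\delta_{\lambda_j}$. Positive semidefiniteness of $G_r$, applied to $\hat\sigma-\nu$, gives
$$N^{-2}\sum_{j<k}G_{jk}\sigma_j\sigma_k\ge\int G\nu\,d\hat\sigma-\tfrac12\mathcal E(\nu)-R_N-C/N .$$
Therefore
$$N^{-2}E(\gamma)\le\int|h-G\nu|\,dm_N+\tfrac12\mathcal E(\nu)+R_N+C/N .\tag{16}$$

By Lemma 4, $F[h]=\int|h-G\nu|\,dm+\frac12\mathcal E(\nu)$. So the right side of (16) has mean $F[h]+O(\log N/N)$.

The left side has mean at least $F[h]$. To see this, take a maximizer $\sigma$ and use conditionally independent signs with means $\sigma(\lambda_j,y_j)$.

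Hence the nonnegative gap in (16) has mean $O(\log N/N)$. With (11), this gives, uniformly in $(x,t)$,
$$\mathbb E\Big|N^{-2}\log\tau-F[h_{x,t}]-2\int|Z-\eta y|\,d(m_N-m)\Big|\le\frac{C\log N}N .$$
Integrate against $\psi''(x)$, and use $|u|^2=\partial_X^2\log\tau$ and $\partial_xF=2\int\eta\,d(2n-\mu)$. This gives the stated bound. The Gaussian limit is the classical central limit theorem for $m_N$. ∎

## 9. Random phases cannot be dispensed with

Take NLS with $y_j=\varphi_j=0$ and $T=0$. Cauchy's formula gives
$$\log\tau(0)=N\log2-\sum_{j<k}G_{jk},\qquad\log\tau(X)=2|X|\sum_j\eta_j-\sum_{j<k}G_{jk}+o(1)\quad(X\to\pm\infty).$$
Integrating $|u|^2=\partial_X^2\log\tau$ by parts yields
$$\int|X|\,|u_N|^2\,dX=2N\log2 .$$
So the mass, which is of order $N$, concentrates at the single macroscopic point $x=0$. Theorem 2(a) therefore fails for these phases. It is restored by independent phase noise of width $e^{-o(N)}$.
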